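# An Estimate Sequence Method with the Optimal Trade-off between Rounds and Accuracy for Submodular Maximization under Packing Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how closely the factor $1-1/e$ can be approached in $r$ rounds of parallel value queries, when the multilinear extension of a monotone submodular function on $n$ elements is maximized under packing constraints. We present the Trimmed Estimate Greedy Method (TEGM), which loses only $O(\log n/(r\log r))$ for $r\le n$ over any convex set with a linear optimization oracle. We prove a matching lower bound for explicit $0/1$ packing constraints. Hence, for $n^{-1/500}\le\epsilon\le 1/15$, a $(1-1/e-\epsilon)$-approximation takes
$$\Theta\left(\frac{\log n}{\epsilon\,\log(\epsilon^{-1}\log n)}\right)$$
rounds. Earlier bounds placed the exponent of $1/\epsilon$ between $1/3$ and $2$. For matroid constraints, TEGM lowers the known exponent from $3$ to $1$.

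## 1. Introduction.

The continuous greedy method [4] maximizes the multilinear extension of a monotone submodular function to within a factor $1-1/e$, over any polytope on which linear functions can be optimized. No better factor is attainable with polynomially many queries [17]. The method is highly sequential, because it takes polynomially many short steps and each needs a new gradient.

Balkanski and Singer [3] proposed to count *rounds* of parallel queries and proved that a constant factor requires $\Omega(\log n/\log\log n)$ of them. Under a cardinality constraint, $O(\epsilon^{-2}\log n)$ rounds suffice for the factor $1-1/e-\epsilon$ [1, 10]. For $m$ packing constraints, Chekuri and Quanrud [5] obtained a bound proportional to $\epsilon^{-4}$. Ene, Nguyen, and Vladu [11] improved it to $O(\epsilon^{-2}\log(n/\epsilon)\log m)$. For a matroid constraint, the known bound is $O(\epsilon^{-3}\log^2 n)$ [2, 6, 11].

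Li, Liu, and Vondrák [16] showed that some polynomial dependence on $1/\epsilon$ is necessary: $r$ rounds lose $\Omega(\min\{1/r,\log^2 n/r^3\})$. For small $\epsilon$ this gives $\Omega(\epsilon^{-1/3}\log^{2/3}n)$ rounds, which leaves a polynomial gap. Diakonikolas and Kornowski [8] recently settled the exponent for packing linear programs. Their model counts products with the constraint matrix, whereas here the constraints are known and the objective is queried.

In this work, we close the gap for packing constraints up to a constant factor. Our analysis is organized around a gap sequence like that of the *augmented estimate sequence*, which Florea and Vorobyov [12] introduced for composite convex minimization. Our estimate functions are separable functions whose slopes are trimmed sums of past gradients. The resulting method needs no smoothness constant, and its round complexity does not depend on the number of constraints (Theorem 5). We then construct instances on which no algorithm does better (Theorem 8).

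Several ingredients come from earlier work. Querying the gradient at an upper bound on the next iterate is due to [11]. Exponentially weighted Lyapunov functions for continuous greedy appear in [9]. Our use of the vertex is a form of the be-the-leader argument [14], and the trimming acts like the coordinatewise entropy of [15]. The lower bound combines the hidden layers of [3], the hidden optimum of [16, 20], and the idea of pointer chasing [19].

**1.1. Assumptions and notation.** The function $f:2^{[n]}\to\mathbb R_+$ is monotone and submodular. That is, the marginals $f(i\mid S)=f(S\cup\{i\})-f(S)$ are nonnegative and nonincreasing in $S$. The multilinear extension $F(x)$ is the expected value of $f$ on a set that contains each $i$ independently with probability $x_i$. We consider the problem
$$F^*=\max_{x\in P}F(x),\tag{1}$$
where $P\subseteq[0,1]^n$ is nonempty, compact, convex, and equipped with a linear optimization oracle. We fix a maximizer $x^*$. A *packing polytope* has the form $\{x\in[0,1]^n: Cx\le\mathbf 1\}$ with $C\ge0$.

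Vector inequalities and the minimum $\wedge$ are coordinatewise, and $(s)_+=\max\{s,0\}$. Logarithms without a base are natural. We define
$$\bar x_i=\max_{x\in P}x_i,\qquad \bar g_i=f(i\mid\emptyset),\qquad M=\max_i\bar x_i\bar g_i .$$
Elements with $\bar x_i=0$ are discarded. Since $F(x)\ge x_i\bar g_i$, we have $M\le F^*$.

## 2. Preliminaries.

**2.1. Augmented estimate sequences.** In Nesterov's framework [18], an estimate function $\psi_k$ accumulates bounds on the objective with total weight $A_k$. Its optimizer $v_k$, called the vertex, determines the next test point.

The augmentation of [12] adds to $\psi_k$ the amount by which the accumulated bounds miss the objective at $x^*$. This amount is unknown, but it is a constant and does not move the vertex. The analysis then reduces to controlling a *gap sequence*: the objective error weighted by $A_k$, plus the difference between the values of $\psi_k$ at the vertex and at $x^*$.

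Two features of this argument have counterparts here. The bounds are compared with the objective only at $x^*$, so they may be loose elsewhere. Also, curvature has to be checked only along the step that is taken.

**2.2. Adaptive rounds.** In one round, an algorithm submits polynomially many sets, chosen using the answers from earlier rounds, and receives their values under $f$. As in [3, 16], only these rounds are counted. Computations involving $P$ alone are free. Algorithms may be randomized, and approximation factors refer to expected values.

**2.3. Poisson extension.** For $y\in\mathbb R_+^n$, let $R_y$ contain each $i$ independently with probability $1-e^{-y_i}$, and set $\Phi(y)=\mathbb E f(R_y)$. Then $\Phi\le F$ on $[0,1]^n$ and $\partial_i\Phi(y)=\mathbb E f(i\mid R_y)$. For $0\le x\le y$, it follows that
$$0\le\nabla\Phi(y)\le\nabla\Phi(x)\le\bar g,\qquad \langle\nabla\Phi(y),y-x\rangle\le\Phi(y)-\Phi(x)\le\langle\nabla\Phi(x),y-x\rangle.\tag{2}$$

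We fix the number of iterations $K\ge128$ and the step size $\tau=1/K$. With high probability, one round of sampling gives a vector $\mathcal G(y)$ such that
$$\big(\nabla\Phi(y)-\tfrac{\tau}{n}\bar g\big)_+\le\mathcal G(y)\le\nabla\Phi(y)\tag{3}$$
(see Appendix A). The inner product of the error with $\bar x$ is then at most $\tau F^*$. In section 3 we assume that (3) holds at every call.

## 3. TEGM.

The method starts at $x_0=0$ and moves along the vertices, $x_{k+1}=x_k+\tau v_{k+1}$. Its parameters are
$$A_k=(1-\tau)^{-k},\quad a_k=A_k-A_{k-1}=\tau A_k,\quad q=(K/16)^{1/3},\quad \delta=\log_q2,\quad c=\tfrac{\tau}{n}\bar x .$$
They satisfy
$$q\ge2,\qquad 1/q\le\delta\le1,\qquad 2q\tau\le1,\qquad \tau q^2\le\delta/16,\qquad \langle\bar g,c\rangle\le\tau F^*.\tag{4}$$
We take $v_0=c$ and choose later vertices in $P+c$. Thus $c\le v_k\le2\bar x$ for all $k$.

**3.1. Relaxed upper bound.** Continuous greedy relies on the inequality $F^*\le\Phi(y)+\langle\nabla\Phi(y),x^*\rangle$. The inner product can be far larger than $F^*$. The inequality survives when the gradient is capped by a vector that does not depend on $y$.

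**Lemma 1.** *There is a vector $\gamma\ge0$ such that $\langle\gamma,x^*\rangle\le F^*$ and*
$$F^*\le\Phi(y)+\langle\nabla\Phi(y)\wedge\gamma,\;x^*\rangle,\qquad y\in\mathbb R^n_+.\tag{5}$$

*Proof.* Let $R^*$ contain each $i$ independently with probability $x_i^*$, independently of $R_y$. Put $R^*_{<i}=R^*\cap[i-1]$ and $\gamma_i=\mathbb Ef(i\mid R^*_{<i})$. Adding the elements of $R^*$ in increasing order gives $\langle\gamma,x^*\rangle=F^*-f(\emptyset)$. In the same way,
$$F^*-\Phi(y)\le\mathbb E\big[f(R_y\cup R^*)-f(R_y)\big]=\sum_i x_i^*\,\mathbb Ef(i\mid R_y\cup R^*_{<i}).$$
The last expectation is at most $\partial_i\Phi(y)$ and at most $\gamma_i$. ∎

**3.2. Trimmed estimate sequence.** Let $w_1,w_2,\ldots\ge0$ be the gradient estimates collected by the method. Since $\gamma$ is unknown, we let the estimate function choose the best cap, at a price that grows logarithmically with the coordinate. With $\lambda_i(s)=(\log_q(4s/c_i))_+$ and $\lambda_i(0)=0$, we define
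$$p_{k,i}(s)=\max_{\theta\ge0}\Big\{\sum_{j=1}^k\min\{a_jw_{j,i},\theta\}-\theta\lambda_i(s)\Big\},\qquad \psi_k(v)=\sum_{i=1}^n\int_0^{v_i}p_{k,i}(s)\,ds.\tag{6}$$
We denote the smallest maximizer by $\theta_{k,i}(s)$. It is either $0$ or one of the numbers $a_jw_{j,i}$. When $\lambda_i(s)$ is an integer, $p_{k,i}(s)$ is the sum of these numbers after the $\lambda_i(s)$ largest have been removed.

Each $p_{k,i}$ is continuous, nonnegative, and nonincreasing. Therefore $\psi_k$ is differentiable, nondecreasing, and concave. We only need approximate vertices, satisfying
$$\langle\nabla\psi_k(v_k),\,u-v_k\rangle\le\tau^2M,\qquad u\in P+c.\tag{7}$$
This holds for $k=0$ because $\psi_0=0$.

The augmenting constant and the gap sequence are
$$W_k=\sum_{j=1}^ka_j\langle w_j\wedge\gamma,x^*\rangle,\qquad \Delta_k=A_k\big(F^*-\Phi(x_k)\big)+\psi_k(v_k)-W_k.\tag{8}$$
They appear only in the analysis.

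**Lemma 2.** *The function $\theta_{k,i}$ is nonincreasing. For $v\ge c_i$, $s>0$, and $\ell=(\log_q(s/v))_+$, we have*
$$p_{k+1,i}(s)-p_{k,i}(s\wedge v)\le\min\big\{\theta_{k+1,i}(s),\ (1-\ell)_+\,a_{k+1}w_{k+1,i}\big\},\tag{9}$$
$$p_{k,i}(s)-p_{k,i}(v)\ge\delta\,\theta_{k,i}(v/2)\quad\text{if }s\le v/4.\tag{10}$$
*Moreover, with $J=\log_q(4nK)$,*
$$\psi_K(x^*+c)\ge W_K-a_KJF^*.\tag{11}$$

*Proof.* Let $\theta,\theta'$ be maximizers in (6) for prices $\lambda<\lambda'$. Adding the two optimality inequalities gives $(\lambda'-\lambda)(\theta-\theta')\ge0$, which proves monotonicity.

For (9), use $\theta=\theta_{k+1,i}(s)$ as a candidate in $p_{k,i}(s\wedge v)$. Since $\lambda_i(s)-\lambda_i(s\wedge v)=\ell$, the left side is at most
$$\min\{a_{k+1}w_{k+1,i},\theta\}-\ell\theta\le(1-\ell)\min\{a_{k+1}w_{k+1,i},\theta\}.$$

The left side of (10) is at least $p_{k,i}(v/4)-p_{k,i}(v/2)$. Use $\theta_{k,i}(v/2)$ as a candidate in $p_{k,i}(v/4)$, and note that $\lambda_i(v/2)-\lambda_i(v/4)=\delta$.

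For $s\le x_i^*$ we have $\lambda_i(s)\le J$, so the candidate $\theta=a_K\gamma_i$ gives
$$p_{K,i}(s)\ge\sum_{j=1}^Ka_j\min\{w_{j,i},\gamma_i\}-a_K\gamma_iJ.$$
Integrating over $[0,x_i^*]$, summing over $i$, and using $\psi_K(x^*+c)\ge\psi_K(x^*)$ yields (11). ∎

**3.3. Formulating TEGM.** To control $\Delta_k$, the increase of the estimate function must be paid for by an increase of $\Phi$. By (9), no payment is due for the part of $v_{k+1}$ above $qv_k$. The gradient at $x_k+q\tau v_k$ is therefore a safe choice for $w_{k+1}$.

A large $q$ reduces the cost $J$ in (11). However, it also raises $\Phi$ at the test point, which weakens (5). We resolve this conflict with a curvature test that compares the gradients at a near point and a far point.

- If the coordinates whose gradient drops noticeably carry little weight, we look far ahead only in those coordinates. We call this a *local* iteration.
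- Otherwise we look far ahead in all coordinates. In such a *global* iteration, the observed drop produces a surplus that pays for the distant test point.

The method is listed in Algorithm 1. Each iteration uses at most two rounds.

---

**Algorithm 1** TEGM

1. Set $x_0=0$ and $v_0=c$.
2. **For** $k=0,\ldots,K-1$:
   - Compute $g_k=\mathcal G(x_k+2\tau v_k)$ and $h_k=\mathcal G(x_k+q\tau v_k)$.
   - Set $B_k=\{i:h_{k,i}<(1-\delta)g_{k,i}\}$ and $\beta_k=\sum_{i\in B_k}g_{k,i}v_{k,i}$.
   - **If** $q\beta_k\le\langle g_k,v_k\rangle$ (local), set $b_{k,i}=qv_{k,i}$ for $i\in B_k$ and $b_{k,i}=2v_{k,i}$ for $i\notin B_k$. Compute $w_{k+1}=\mathcal G(x_k+\tau b_k)\wedge g_k$.
   - **Else** (global), set $b_k=qv_k$ and $w_{k+1}=h_k$.
   - Form $\psi_{k+1}$ by (6) and find $v_{k+1}\in P+c$ satisfying (7).
   - Set $x_{k+1}=x_k+\tau v_{k+1}$.
3. **Return** $\hat x=x_K-c$.

---

The output is an average of points of $P$, so it is feasible. We denote the test point by $y_{k+1}=x_k+\tau b_k$. Since $2v_k\le b_k\le qv_k$, both branches give a vector $w_{k+1}$ that obeys the bounds (3) at $y_{k+1}$.

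**3.4. Convergence analysis.** Let $I_k=\Phi(x_k)-\Phi(x_{k-1})$ for $k\ge1$, and define the *surplus*
$$\mathcal S_{k+1}=A_{k+1}I_{k+1}-\Big[\psi_{k+1}(v_{k+1})-\psi_k(v_k)-\langle\nabla\psi_k(v_k),v_{k+1}-v_k\rangle\Big].\tag{12}$$
We set $I_0=\mathcal S_0=0$ and abbreviate $\vartheta_{k,i}=\theta_{k,i}(v_{k,i}/2)$.

**Lemma 3.** *Every iteration $k$ satisfies*
$$\mathcal S_{k+1}\ge\frac12\sum_iv_{k+1,i}\big(a_{k+1}\partial_i\Phi(x_{k+1})-\vartheta_{k+1,i}\big)_+\ge0.\tag{13}$$
*A global iteration also satisfies*
$$\mathcal S_{k+1}\ge\frac\delta4\sum_{i\in B_k}v_{k,i}\min\{a_{k+1}g_{k,i},\vartheta_{k,i}\}.\tag{14}$$

*Proof.* Write $v=v_k$, $u=v_{k+1}$, $b=b_k$, $w=w_{k+1}$, and $a=a_{k+1}$. Join $x_k$ to $x_{k+1}$ by the nondecreasing polygonal path through the points $x_k+\tau z$ with
$$z=0,\quad u\wedge2v,\quad u\wedge b,\quad u\wedge qv,\quad u .$$
For all but finitely many $s\in(0,u_i)$, exactly one point of the path has $i$th coordinate $x_{k,i}+\tau s$. Let $\mu_i(s)$ be the value of $\partial_i\Phi$ at that point. Then
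$$A_{k+1}I_{k+1}=a\sum_i\int_0^{u_i}\mu_i(s)\,ds.$$
By (2), $\mu_i(s)\ge\partial_i\Phi(x_{k+1})\ge0$. For each $z\in\{2v,b,qv\}$, (2) also gives
$$\mu_i(s)\ge\partial_i\Phi(x_k+\tau z)\qquad\text{whenever } s<z_i.\tag{15}$$

Put $\rho_i(s)=p_{k+1,i}(s)-p_{k,i}(s\wedge v_i)$. Substituting (6) into (12), we obtain
$$\mathcal S_{k+1}=\sum_i\left[\int_0^{u_i}\big(a\mu_i(s)-\rho_i(s)\big)\,ds+\int_{u_i\wedge v_i}^{v_i}\big(p_{k,i}(s)-p_{k,i}(v_i)\big)\,ds\right].\tag{16}$$
The second integrand is nonnegative. So is the first, as (9) and (15) show in three cases.

- If $s<b_i$, then $\mu_i(s)\ge w_i$ and $\rho_i(s)\le aw_i$.
- If $b_i\le s<qv_i$, then the iteration is local, $i\notin B_k$, and $s\ge2v_i$. Hence $\rho_i(s)\le(1-\delta)aw_i$, while $\mu_i(s)\ge h_{k,i}\ge(1-\delta)g_{k,i}\ge(1-\delta)w_i$.
- If $s\ge qv_i$, then $\rho_i(s)\le0$.

We may therefore bound (16) from below by restricting the ranges of integration. For $s\in(u_i/2,u_i)$, Lemma 2 gives $\rho_i(s)\le\vartheta_{k+1,i}$. Together with $\mu_i(s)\ge\partial_i\Phi(x_{k+1})$, this proves (13).

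Now let the iteration be global, and take $i\in B_k$ and $s<v_i/4$. If $s<u_i$, the first integrand is at least $a(g_{k,i}-h_{k,i})\ge\delta ag_{k,i}$. If $s>u_i$, the second integrand is at least $\delta\vartheta_{k,i}$ by (10). Integrating over $(0,v_i/4)$ proves (14). ∎

Next, we bound the cost of looking ahead.

**Lemma 4.** *Every iteration $k$ satisfies*
$$a_{k+1}\big(\Phi(y_{k+1})-\Phi(x_k)\big)\le a_{k+1}(3I_k+\tau F^*)+\tfrac12(\mathcal S_k+\mathcal S_{k+1}).\tag{17}$$

*Proof.* For $k=0$, we have $\Phi(y_1)-\Phi(0)\le q\tau\langle\bar g,c\rangle\le\tau F^*$.

Let $k\ge1$. By (2), $\tau\langle g_k,v_k\rangle\le\tau\langle\nabla\Phi(x_k),v_k\rangle\le I_k$. We pass from $x_k$ to $y_{k+1}$ through $x_k+2\tau v_k$ and apply (2) to both segments. Since $b_k\le2q\bar x$, replacing the gradient at the intermediate point by $g_k$ costs at most $2q\tau^2F^*\le\tau F^*$. Thus
$$\Phi(y_{k+1})-\Phi(x_k)\le2I_k+\tau\langle g_k,b_k-2v_k\rangle+\tau F^*.$$

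In a local iteration, the middle term is at most $\tau q\beta_k\le\tau\langle g_k,v_k\rangle\le I_k$, and (17) follows.

In a global iteration, it is at most $\tau q\langle g_k,v_k\rangle\le\tau q^2\beta_k\le\delta\beta_k/16$. Add (13) for iteration $k-1$ to (14) for iteration $k$. Using $\nabla\Phi(x_k)\ge g_k$, $a_{k+1}\ge a_k$, and $\delta\le1$, we get
$$\mathcal S_k+\mathcal S_{k+1}\ge\frac\delta4\sum_{i\in B_k}v_{k,i}\Big[(a_kg_{k,i}-\vartheta_{k,i})_++\min\{a_kg_{k,i},\vartheta_{k,i}\}\Big]=\frac\delta4a_k\beta_k\ge\frac\delta8a_{k+1}\beta_k .$$
This gives (17) again. ∎

**Theorem 5.** *For $K\ge128$, TEGM uses at most $2K$ rounds and returns $\hat x\in P$ with*
$$\mathbb E\,F(\hat x)\ge\left(1-\frac1e-\frac1K\Big(\frac{7\log n}{\log K}+18\Big)\right)F^*.\tag{18}$$
*The numbers of value queries, linear optimization calls, and real-number operations are polynomial in $n$ and $K$.*

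*Proof.* Suppose first that (3) holds at every call. Lemma 1 gives
$$\langle w_{k+1}\wedge\gamma,x^*\rangle\ge F^*-\Phi(y_{k+1})-\tau F^*.$$
Combining this with (7), (8), and (12), we obtain
$$\Delta_{k+1}-\Delta_k\le a_{k+1}\big(\Phi(y_{k+1})-\Phi(x_k)+\tau F^*\big)-\mathcal S_{k+1}+\tau^2F^*.$$
Lemma 4 turns this into
$$\Delta_{k+1}+\tfrac12\mathcal S_{k+1}\le\Delta_k+\tfrac12\mathcal S_k+a_{k+1}(3I_k+2\tau F^*)+\tau^2F^*.$$
We sum over $k$, using $\Delta_0\le F^*$, $a_{k+1}\le\tau A_K$, and $\sum_kI_k\le\Phi(x_K)$. The result is
$$\Delta_K\le F^*+\tau A_K\big(3\Phi(x_K)+2F^*\big)+\tau F^*.\tag{19}$$
In the other direction, the concavity of $\psi_K$, (7), and (11) imply
$$\Delta_K\ge A_K\big(F^*-\Phi(x_K)\big)-\tau A_KJF^*-\tau^2F^*.\tag{20}$$
By (2) and (4),
$$\Phi(x_K)\le F(\hat x)+\tau F^*\le(1+\tau)F^*.\tag{21}$$

Combine (19) with (20) and divide by $A_K\ge e$. With (21), this gives $F^*-\Phi(x_K)\le F^*/e+\tau(J+7)F^*$, and therefore
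$$F(\hat x)\ge\big(1-1/e-\tau(J+8)\big)F^*.$$
Since $K\ge2^7$, we have $q\ge K^{1/7}$ and $J\le7\log n/\log K+9$.

Appendix A implements the method within the stated resources, so that (3) fails at some call with probability at most $\tau$. This costs a further $\tau F^*$ in expectation. ∎

## 4. Lower bound.

We now show that the rate in (18) is optimal for packing constraints. The instance consists of $T$ stages of equal weight. The constraints carry a hidden pointer from each stage to the next, and the objective reveals one letter of the way forward per round. An algorithm that stops early must abandon the hidden track, which costs a constant fraction of one stage.

Let $r\ge2$ and $n\ge r^{440}$. We set
$$\eta=\frac1{200r},\quad d=\frac4{\eta^2},\quad L=\min\Big\{r,\Big\lfloor\frac{\log n}{440\log r}\Big\rfloor\Big\},\quad T=\Big\lceil\frac{r+1}L\Big\rceil,\quad N=\Big\lfloor\frac n{Td^{L+2}}\Big\rfloor .$$
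Since $2T\le d=(400r)^2\le r^{20}$, we have
$$r+1\le TL\le2r,\qquad \frac1d\le\eta\le L\eta\le\frac1{100T},\qquad d^{11L}\le\sqrt n,\qquad N\ge\frac n{d^{L+3}}.\tag{22}$$

**4.1. The constraints.** An element is a triple $(\nu,j,z)$. Here $\nu\in[N]$ is its chain, $j\in[T]$ is its stage, and $z=(z_0,\ldots,z_{L+1})\in[d]^{L+2}$ is its word. In stage $1$, only words with $z_0=1$ are present. We pad the ground set to size $n$ with elements that affect neither the objective nor the constraints below.

The polytope $P\subseteq[0,1]^n$ is defined by the following inequalities for every chain $\nu$:
$$\sum_zx_{(\nu,j,z)}\le1,\qquad j\in[T],\tag{23}$$
$$\sum_{z:\,z_L=s}x_{(\nu,j-1,z)}+\sum_{z:\,z_0\ne s}x_{(\nu,j,z)}\le1,\qquad 2\le j\le T,\ \ s\in[d].\tag{24}$$
These are at most $n$ packing constraints with $0/1$ coefficients. They depend only on $n$ and $r$.

Let $E_j$ be the set of elements in stage $j$. We write $|S|_X=|S\cap X|/N$ for sets and $|x|_X=\sum_{i\in X}x_i/N$ for vectors.

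**4.2. The objective.** Set $\sigma_{\nu,0}=1$. Draw the letters $\sigma_{\nu,t}$ for $1\le t\le TL$ and $\omega_{\nu,j}$ for $j\in[T]$ independently and uniformly from $[d]$. We write $\sigma_t=(\sigma_{\nu,t})_{\nu\in[N]}$. The *target* of chain $\nu$ in stage $j$ is the word
$$(\sigma_{\nu,(j-1)L},\ \ldots,\ \sigma_{\nu,jL},\ \omega_{\nu,j}).$$
We partition $E_j$ by the first position at which a word differs from its target.

- $Z_j$ contains the elements that differ at position $0$.
- $D_t$, for $t=(j-1)L+\ell$ and $0\le\ell<L$, contains the elements that first differ at position $\ell+1$. We denote this range of $t$ by $\mathcal T_j$.
- $H_j$ contains the elements that agree at positions $0,\ldots,L$. Its subset $O_j$ contains the $N$ elements that agree everywhere.

The set $D_t$ is determined by $\sigma_0,\ldots,\sigma_{t+1}$. Each of its elements carries the letter $\sigma_{\nu,t}$ at position $\ell$.

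On $[0,1]$, let $\varphi(p)=e^{-p}$ for $p\le\eta$ and $\varphi(p)=e^{-\eta}(1+\eta-p)$ for $p\ge\eta$. The objective is $f=\frac1T\sum_jf_j$, where
$$f_j(S)=\min\Big\{1-\eta,\ \ 1-\varphi(|S|_{O_j})\exp\Big(-|S|_{E_j\setminus O_j}+\frac12\sum_{t\in\mathcal T_j}\big(|S|_{D_t}-\eta\big)_+\Big)\Big\}.\tag{25}$$

The product in (25) splits into factors that depend on the counts in disjoint classes. Each factor is positive, nonincreasing, and convex. Hence one minus the product has nonnegative, nonincreasing marginals. Truncation at a constant preserves this property, so $f$ is monotone and submodular, with $f(\emptyset)=0$.

The indicator vector of $\bigcup_jO_j$ satisfies (23) and (24), and $\varphi(1)\le\eta$. Therefore $F^*=1-\eta$, and the optimum is attained by a set.

**4.3. Analysis of $r$ rounds.** For $t\ge1$, let $f^{(t)}$ be obtained from $f$ by replacing $\varphi(p)$ with $e^{-p}$ and deleting the terms of all $D_{t'}$ with $t'\ge t$. This function depends only on $\sigma_0,\ldots,\sigma_t$.

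**Lemma 6.** *Fix $t\ge1$, the letters $\sigma_0,\ldots,\sigma_{t-1}$, and a set $S$. Over the remaining letters,*
$$\Pr\big[f(S)\ne f^{(t)}(S)\big]\le4r\,e^{-2\sqrt n}.$$

*Proof.* Consider a stage $j$. If $|S|_{E_j}\ge2/\eta$, the product in (25) and its modified version are both at most $e^{-(2/\eta-1)/2}\le\eta$. Both stage values then equal $1-\eta$.

Suppose that $|S|_{E_j}<2/\eta$. The two stage values agree unless $|S|_X>\eta$, where $X=O_j$ or $X=D_{t'}$ for some $t'\in\mathcal T_j$ with $t'\ge t$.

Membership in such an $X$ requires a prescribed position of the word to match a letter that is still uniformly random. The number of matching elements of $S\cap E_j$, divided by $N$, has mean $|S|_{E_j}/d\le\eta/2$. It is a sum of $N$ independent terms in $[0,d^{L+2}/N]$, one for each chain. By Hoeffding's inequality and (22), it exceeds $\eta$ with probability at most
$$\exp\big(-2N/d^{2L+5}\big)\le\exp\big(-2n/d^{3L+8}\big)\le e^{-2\sqrt n}.$$
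There are at most $TL+T\le4r$ sets $X$ in total. ∎

**Lemma 7.** *For every choice of the letters and every $x\in P$,*
$$F(x)\le1-\exp\Big(-1+\frac{1-|x|_{H_T}}{2T}-\frac{L\eta}2\Big)+\frac1T\sum_j|x|_{O_j}.\tag{26}$$

*Proof.* For a set or a vector, define the linear quantity
$$\kappa_j=|\cdot|_{E_j}-\frac12\sum_{t\in\mathcal T_j}|\cdot|_{D_t}=\frac12\big(|\cdot|_{E_j}+|\cdot|_{Z_j}+|\cdot|_{H_j}\big).$$
The exponent in (25) lies between $-\kappa_j(S)-L\eta/2$ and $0$. Since $\varphi(p)\ge1-p$,
$$f_j(S)\le1-e^{-\kappa_j(S)-L\eta/2}+|S|_{O_j}.$$
Jensen's inequality, over the stages and the random set defining $F$, gives
$$F(x)\le1-\exp\Big(-\frac1T\sum_j\kappa_j(x)-\frac{L\eta}2\Big)+\frac1T\sum_j|x|_{O_j}.$$

By (23), $|x|_{E_j}\le1$. Apply (24) with $s=\sigma_{\nu,(j-1)L}$ and average over $\nu$. This gives $|x|_{Z_j}\le1-|x|_{H_{j-1}}$ for $j\ge2$. The same holds for $j=1$ with the convention $|x|_{H_0}=1$, because $Z_1$ is empty. Thus
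$$\kappa_j(x)\le1+\tfrac12\big(|x|_{H_j}-|x|_{H_{j-1}}\big),$$
and the sum over $j$ telescopes to give (26). ∎

**Theorem 8.** *Let $r\ge2$ and $n\ge r^{440}$. Consider a randomized algorithm that knows $P$, makes at most $e^{\sqrt n}$ value queries in $r$ rounds, and returns $x\in P$. For some monotone submodular $f$,*
$$\mathbb E\,F(x)\le\left(1-\frac1e-\min\Big\{\frac1{14},\ \frac{\log n}{12000\,r\log r}\Big\}\right)F^*.\tag{27}$$

*Proof.* Fix the random bits of the algorithm and draw $f$ as above. Consider the *idealized run*, in which round $t$ is answered by $f^{(t)}$, stopping if the query budget would be exceeded. If this run fails to return a point of $P$, we take its output to be $0$.

By induction, the queries of round $t$ in this run depend only on $\sigma_0,\ldots,\sigma_{t-1}$. By Lemma 6 and a union bound, the idealized run coincides with the real run except with probability at most $4re^{-\sqrt n}\le\eta$.

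The idealized output $x'$ depends only on $\sigma_0,\ldots,\sigma_r$. As $TL>r$, it is independent of $\sigma_{TL}$ and of all letters $\omega_{\nu,j}$. Together with (23), this gives $\mathbb E|x'|_{H_T}\le1/d$ and $\mathbb E|x'|_{O_j}\le1/d$. Lemma 7, Jensen's inequality, and (22) now yield
$$\mathbb E\,F(x')\le1-e^{-1+0.49/T}+\frac{0.01}T\le1-\frac1e-\frac{0.17}T .$$
Since $f\le1$ and $F^*=1-\eta$, the real output satisfies
$$\mathbb E\,F(x)\le1-\frac1e-\frac{0.16}T\le\Big(1-\frac1e-\frac{0.15}T\Big)F^*.$$
This remains true after averaging over the random bits, so it holds for some fixed choice of the letters. Finally,
$$\frac1T\ge\frac L{2r}\ge\frac12\min\Big\{1,\frac{\log n}{880\,r\log r}\Big\},$$
which gives (27). ∎

## 5. Discussion.

The two theorems determine the round complexity jointly in $n$ and $\epsilon$.

**Corollary 9.** *Let $n$ be sufficiently large and $n^{-1/500}\le\epsilon\le1/15$. The number of rounds necessary and sufficient for a $(1-1/e-\epsilon)$-approximation of (1) over packing polytopes is*
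$$\Theta\left(\frac{\log n}{\epsilon\,\log(\epsilon^{-1}\log n)}\right).\tag{28}$$
*The same holds over the class of all sets $P$ of subsection 1.1.*

*Proof.* Put $X=\epsilon^{-1}\log n$, so that $\log X\le2\log n$. For $K=\lceil64X/\log X\rceil$, we have $K\ge128$ and $\log K\ge\frac12\log X$. The loss in (18) is then at most $(14+36)\epsilon/64<\epsilon$.

For $r=\lfloor X/(13000\log X)\rfloor$ and large $n$, we have $2\le r\le n^{1/440}$ and $\log r\le\log X$. The loss in (27) then exceeds $\epsilon$. ∎

In particular, for $\epsilon=n^{-\alpha}$ with fixed $0<\alpha\le1/500$, the complexity is $\Theta(1/\epsilon)$, with no logarithmic factor.

For a matroid, the fractional output can be rounded without further rounds. Given a point $x$ of the matroid polytope, swap rounding [7] produces an independent set $S$ with $\mathbb Ef(S)\ge F(x)$, and it makes no queries to $f$. The upper bound in (28) therefore holds for the discrete problem under any matroid constraint. Table 1 compares the results.

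Table 1: Rounds for the factor $1-1/e-\epsilon$, in the range of Corollary 9

| Constraint | Earlier upper bound | This work |
|---|---|---|
| $m$ packing constraints | $O(\epsilon^{-2}\log(n/\epsilon)\log m)$ [11] | (28), tight |
| Linear optimization oracle | polynomial in $n$ and $1/\epsilon$ [4] | (28), tight |
| Matroid | $O(\epsilon^{-3}\log^2n)$ [2, 6, 11] | upper bound in (28) |

Two limits of these results should be noted. Theorem 8 uses the coupling constraints (24), so we do not claim that the dependence on $\epsilon$ is optimal for a single matroid or cardinality constraint. Also, our bounds concern rounds of queries to $f$. The computation between rounds takes polynomial time but, unlike for the packing algorithm of [11], we have not shown that it has small parallel depth.

## Appendix A. Implementation of TEGM.

*Gradient estimates.* The values $\bar g_i$ are obtained in the first round, along with the samples for $g_0$ and $h_0$. Each sample $f(i\mid R_y)$ lies in $[0,\bar g_i]$. By Hoeffding's inequality, the average of $O(n^2K^2\log(nK))$ samples is within $\tau\bar g_i/(2n)$ of $\partial_i\Phi(y)$, except with probability $1/(3nK^2)$.

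We subtract $\tau\bar g_i/(2n)$ from this average and take the positive part, which gives (3). There are at most $3K$ calls, so all coordinates of all calls are correct with probability at least $1-\tau$. In every case, $0\le\mathcal G(y)\le\bar g$.

*Vertices.* We use the following result of Jaggi [13, Theorem 2], stated for maximization. Let $\psi$ be concave and differentiable on a compact convex set. Suppose that, for all $u,v$ in the set and $\alpha\in[0,1]$,
$$\psi(v+\alpha(u-v))\ge\psi(v)+\alpha\langle\nabla\psi(v),u-v\rangle-\tfrac12C_\psi\alpha^2.$$
Then among the first $t\ge2$ Frank–Wolfe iterates there is a point $v$ with $\max_u\langle\nabla\psi(v),u-v\rangle\le7C_\psi/(t+2)$.

Since $\theta_{k,i}\le a_K\bar g_i$, the function $p_{k,i}$ is Lipschitz on $[c_i,\infty)$ with constant $a_K\bar g_i/(c_i\log q)$. On $P+c$ we may therefore take
$$C_{\psi_k}=\sum_i\frac{\bar x_i^2\,a_K\bar g_i}{c_i\log q}\le\frac{n^2A_KM}{\log2}\le6n^2M.$$
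Hence (7) is reached with $O(n^2K^2)$ linear optimization calls and no queries to $f$.
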